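\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bbH}{\mathbb H}
\newcommand{\calF}{\mathcal F}
\newcommand{\calN}{\mathcal N}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Hybrid trace formula for thin groups]{A hybrid trace formula for thin subgroups of $\PSL_2(\R)^2$}
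\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a prime geodesic theorem, with a power saving, for the elliptic-hyperbolic classes of a family of infinite covolume subgroups of $\PSL_2(\R)^2$. It applies to every non-arithmetic triangle group or Veech lattice, paired with a non-trivial unbounded Galois conjugate. The number of classes of norm at most $T$ is asymptotic to $cT^\delta(\log T)^{-3/2}$ with $\frac12<\delta<1$. The Sato-Tate law that holds for lattices fails, and is replaced by another universal law: the traces of the elliptic parts are uniformly distributed.
\end{abstract}
\maketitle

\section*{Introduction}
Let $G=\PSL_2(\R)$ and let $\Gamma\subset G\times G$ be discrete. If $\gamma=(\gamma_1,\gamma_2)\in\Gamma$ and $\gamma_2$ is hyperbolic, we write $\ell_\gamma$ for the translation length of $\gamma_2$ and $\rho_\gamma=e^{\ell_\gamma}$. Such an element is elliptic-hyperbolic if $\gamma_1$ is a rotation, by an angle $\theta_\gamma\in\R/2\pi\mathbb Z$. For an irreducible lattice, these classes are counted by Selberg's hybrid trace formula. Kelmer \cite{K1,K2} showed in this way that the primitive classes with $\rho_\gamma\le T$ number about $2\Li(T)$, and that their angles follow the Sato-Tate law $\frac1\pi\sin^2(\frac\theta2)d\theta$.

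Non-arithmetic Fuchsian groups are a second source of such classes. For example, the Hecke group generated by $z\mapsto-1/z$ and $z\mapsto z+2\cos\frac\pi5$ is a subgroup of infinite index in the Hilbert modular group of $\mathbb Q(\sqrt5)$. Its elliptic-hyperbolic classes are the closed geodesics whose Galois conjugate is elliptic. The quotient $\Gamma\bs\bbH^2$ now has infinite volume. Moreover, these classes lie on a wall of the Weyl chamber, which the counting theory for thin groups does not reach. The purpose of this paper is to count them.

We call a finitely generated group $\Gamma\subset G\times G$ \emph{admissible} if
\begin{enumerate}
\item both projections $\Gamma\to\Gamma_j\subset G$ are injective, and $\Gamma_2$ is discrete and non-elementary;
\item $\Gamma_1$ has algebraic entries, and $\gamma_1$ is parabolic whenever $\gamma_2$ is.
\end{enumerate}
Up to conjugation, this includes every finitely generated subgroup of an irreducible lattice whose second projection is discrete and non-elementary. With $\|\cdot\|$ the Hilbert-Schmidt norm, let $\delta\le1$ be the abscissa of convergence of
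\begin{equation}\label{e:series}
\sum_{\gamma\in\Gamma}\|\gamma_1\|^{-1}\|\gamma_2\|^{-2s}.
\end{equation}
For an interval $I\subset[0,\infty)$, let $\calN(T,I)$ be the number of primitive conjugacy classes with $\gamma_2$ hyperbolic, $\rho_\gamma\le T$ and $|\tr\gamma_1|\in I$. Define $E_r(x)$ for $x\ge0$ by
\[
E_r(2\cos\tfrac\theta2)=\frac{\cosh((\pi-\theta)r)}{\cosh(\pi r)}\quad(0\le\theta\le\pi),\qquad E_r(2\cosh\tfrac\ell2)=\cos(r\ell).
\]

\begin{thm}\label{t:main}
Let $\Gamma$ be admissible with $\delta>\frac12$. Then $\delta<1$. There are $r_0,\eta>0$ and an even analytic function $s(r)=\delta-br^2+O(r^4)$ with $b>0$, such that for every interval $I\subset[0,X]$,
\[
\calN(T,I)=\frac1\pi\int_{-r_0}^{r_0}\Li(T^{s(r)})\int_IE_r(x)\,dx\,dr+O_X(T^{\delta-\eta}).
\]
In particular, for a fixed bounded interval of positive length,
\[
\calN(T,I)=\frac{|I|}{\delta\sqrt{\pi b}}\,\frac{T^\delta}{(\log T)^{3/2}}\Big(1+O\Big(\frac1{\log T}\Big)\Big).
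\]
\end{thm}

\begin{cor}\label{c:angles}
Under the same assumptions, the angles of the primitive elliptic-hyperbolic classes, ordered by $\rho_\gamma$, are equidistributed with respect to $\frac14|\sin(\frac\theta2)|\,d\theta$.
\end{cor}

\begin{rem}
If $\delta\le\frac12$ we prove only the bound $\calN(T,I)\lesssim T^{1/2+\eps}$ (Remark \ref{r:small}). So Theorem \ref{t:main} covers all admissible groups for which the count has growth exponent larger than $\frac12$. We do not treat more than two factors, and $\eta$ is not explicit.
\end{rem}

The condition on $\delta$ can be checked geometrically.

\begin{thm}\label{t:energy}
Let $\Gamma$ be admissible with $\Gamma_2$ a lattice. Let $\Phi_0:\bbH\to\bbH$ be a smooth map with $\Phi_0(\gamma_2z)=\gamma_1\Phi_0(z)$, and let $\mathcal E$ be the mean value of $\frac12|d\Phi_0|^2$ on $\Gamma_2\bs\bbH$. If $\mathcal E<1$, then $\delta\ge\frac12(1+\sqrt{1-\mathcal E})$. In particular, $\delta>\frac12$ if $\Phi_0$ is holomorphic or antiholomorphic and is not an isometry.
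\end{thm}

Such holomorphic maps are the components of modular embeddings. They exist for all triangle groups \cite{CW} and all Veech lattices \cite{Mo}, and we get

\begin{cor}\label{c:veech}
Let $\Lambda$ be a triangle group or a Veech lattice. Let $\sigma$ be a Galois conjugation, non-trivial on the invariant trace field, for which $\Lambda^\sigma$ is unbounded, and realize $\Lambda^\sigma$ in $G$. Then Theorem \ref{t:main} and Corollary \ref{c:angles} hold for $\Gamma=\{(g^\sigma,g):g\in\Lambda\}$.

For a non-arithmetic Veech lattice in genus two, the number of primitive hyperbolic classes whose dilatation is a Salem number below $x$ is asymptotic to $c\,x^{2\delta}(\log x)^{-3/2}$, with $c>0$ and $1<2\delta<2$.
\end{cor}

\begin{rem}
For the Hecke group above, $\mathcal E=\frac13$ and $\delta\ge\frac12+\frac1{\sqrt6}=0.908\ldots$. Bogomolny and Schmit \cite{BS} studied the joint distribution of lengths and conjugate lengths in this group numerically, under a scaling ansatz. Their fit \cite[(42)]{BS}, extrapolated to the wall, suggests an exponent of about $0.91$. Modular embeddings were applied to length multiplicities in \cite{BCDT}. Salem elements of Veech groups appear in the work of Avila and Delecroix \cite{AD} on weak mixing.
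\end{rem}

\begin{rem}
Holonomy is known to equidistribute for lattices in rank one \cite{SW}, for geometrically finite groups \cite{MMO}, and for Anosov groups \cite{CF}. The counting results for thin groups in higher rank, from \cite{Sa} to the recent \cite{ELO,KOP}, concern those components of the Cartan or Jordan projection in which the group is Anosov, relatively Anosov or transverse. They do not control $\gamma_1$ when $\Gamma_1$ is dense, as it is here. We know of no earlier asymptotic formula for the elliptic-hyperbolic classes of a thin group with a dense projection to $G$.
\end{rem}

The number $s(r)(1-s(r))$ is the lowest eigenvalue of the Laplacian on $\Gamma_2\bs\bbH$, twisted by a principal series representation of the first factor. As in the work of Phillips and Sarnak on homology classes \cite{PS}, the main term comes from a band of such eigenvalues. The twist is infinite dimensional, and this causes two difficulties. First, we must show that the band is isolated. We use the method of Bourgain and Gamburd \cite{BG}, through the flattening lemma of \cite{BdS,BIS}. For random walks supported near the identity, gaps of this kind are due to Bourgain \cite{Bo} and to Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}, and Kogler \cite{Ko} used them to prove a local limit theorem. Here the inequality $\delta>\frac12$ and a large deviation estimate take the place of closeness to the identity. Second, the operators are not of trace class. We truncate the trace and show that few of the relevant closed geodesics leave the truncated region.

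\section{Notation and preliminaries}
We write $A\lesssim B$ for $A=O(B)$. Implied constants may depend on $\Gamma$, on the trace bound $X$, and on small fixed parameters such as $\eps$. The letters $c,C$ denote positive constants that may change from line to line. In an exponent such as $C\eps L$, the constant $C$ does not depend on $\eps$. The parameter $L$ is large. Except in Lemma \ref{l:bottom}, Remark \ref{r:small} and the proof of Theorem \ref{t:energy}, we assume $\delta>\frac12$.

This assumption implies that $\Gamma_1$ is dense. Indeed, $\Gamma_1$ contains a non-abelian free group, so it is either dense or discrete. If it were discrete, \eqref{e:series} would be dominated by $\sum(\|\gamma_1\|^{-1-2s}+\|\gamma_2\|^{-1-2s})$, which converges for $s>\frac12$.

\subsection{Geometry}
Recall that $\|g\|^2=2\cosh d(i,gi)$. We write $\gamma z$ for $\gamma_2z$ and $B(z,R)$ for a hyperbolic disc. Put $\hgt(z)=d(z,\Gamma_2i)$, and fix a fundamental domain $\calF$ for $\Gamma_2$ on which $\hgt(z)=d(z,i)$. The quotient $\Gamma_2\bs\bbH$ consists of finitely many cusps and funnels and a compact part, which meets every closed geodesic. We use the following standard consequences.

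\begin{enumerate}
\item[(G1)] If $\hgt(z)\ge R+C$, then $B(z,R)$ lies in a horodisc or a half plane that is precisely invariant under a cyclic subgroup.
\item[(G2)] The function $m(z)=\#\{\gamma:d(z,\gamma z)\le2\}$ is $O(e^{\hgt(z)})$. Its integral over the points of $\calF$ within distance $1$ of the convex core and with $\hgt(z)\le L$ is $O(L)$.
\item[(G3)] There are $O(e^L)$ hyperbolic classes with $\ell_\gamma\le L$, and $O(Le^{L/2})$ non-hyperbolic $\gamma_2$ with $d(i,\gamma i)\le L$.
\item[(G4)] If $d(i,\gamma i)\le L$, the entries of $\gamma_1$ lie in a fixed number field, have a common denominator at most $e^{CL}$, and have all conjugates bounded by $e^{CL}$.
\end{enumerate}
To see (G4), cut $[i,\gamma i]$ into bounded pieces and cusp excursions. This writes $\gamma$ as a product of $O(L)$ generators and of powers $p^{k}$ of finitely many parabolic elements, with $\sum\log(2+|k|)\lesssim L$. The entries of $p_1^k$ are linear in $k$.

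We also fix a Lipschitz map $\Phi:\bbH\to\bbH$ with $\Phi(\gamma z)=\gamma_1\Phi(z)$. To construct it, use on each cuspidal horodisc an isometry conjugating $p_2$ to $p_1$. Extend equivariantly over the rest of the convex hull, which is cocompact, and compose with the nearest point projection onto the convex hull.

\begin{lem}\label{l:path}
Consider a path in $\bbH$ of length $O(L)$ from $w_1$ to $w_2$.
\begin{enumerate}
\item For every $w\in\bbH$, the oscillation of $d(w,\cdot)$ on the path is at least $\frac12d(w_1,w_2)-O(\log L)$.
\item If $w_2=gw_1$ and $|\tr g|\le X$, the path contains a point $w$ with $d(w,gw)=O(\log L)$.
\end{enumerate}
\end{lem}
\begin{proof}
The path passes within $O(\log L)$ of every point of $[w_1,w_2]$ \cite[III.H.1.6]{BH}. Put $d=d(w_1,w_2)$. Some point of this segment is within $\frac12(d(w,w_1)+d(w,w_2)-d)+O(1)$ of $w$, which gives (1). For the midpoint $w_0$, the hyperboloid model gives
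\[
\cosh d(w_0,gw_0)=\frac{1+2\cosh d+\cosh d(w_1,g^2w_1)}{2+2\cosh d}.
\]
Since $g^2=\tr(g)g-1$, we have $\cosh d(w_1,g^2w_1)\lesssim\cosh d$. This gives (2).
\end{proof}

\subsection{Representations}
Let $R_\alpha$ be the rotation of $\R^2$ by $\alpha$, and let $K\subset G$ be the group of these rotations. We use the coordinates and Haar measure
\begin{equation}\label{e:coord}
g=R_\alpha\begin{pmatrix}e^{u/2}&y\\0&e^{-u/2}\end{pmatrix},\qquad dg=\tfrac1\pi e^{u/2}d\alpha\,du\,dy\qquad(0\le\alpha<\pi).
\end{equation}
Thus $\tr g=2\cosh(\frac u2)\cos\alpha+y\sin\alpha$ and $\|g\|^2=2\cosh u+y^2$.

For $r\in\R$, the principal series $\pi_r$ acts by $\pi_r(g)\vp(v)=\vp(g^{-1}v)$ on even functions on $\R^2\setminus\{0\}$ that are homogeneous of degree $-1-2ir$. The norm is that of $L^2$ of the unit circle, with its probability measure. The Poisson kernel is $P(gi,v)=|g^{-1}v|^{-2}$. By \emph{tempered} we mean one of the $\pi_r$ or one of the discrete series $\pi^\pm_k$, $k\ge1$. The Plancherel formula \cite{La} reads
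\begin{equation}\label{e:planch}
f(x)=\int\tr\big(\pi(x)\pi(\check f)\big)\,d\pi,\qquad f\in C_c^\infty(G),\quad\check f(g)=f(g^{-1}),
\end{equation}
where $d\pi$ is $\frac1{4\pi}r\tanh(\pi r)dr$ on $\R$ and gives mass $\frac{2k-1}{4\pi}$ to each $\pi_k^\pm$.

Choose a basis $Z_1,Z_2,Z_3$ of the Lie algebra, with $Z_3$ tangent to $K$, such that the Casimir operator is $Z_1^2+Z_2^2-Z_3^2$. Put $D=(1-\sum Z_j^2)^{1/2}$. On vectors of weight $n$, the operator $D^2$ equals $\frac54+r^2+2n^2$ in $\pi_r$, and $1+k(1-k)+2n^2$ in $\pi_k^\pm$, where $|n|\ge k$. Hence $D\ge\max(|n|,|r|)$ in the first case and $D\ge|n|\ge k$ in the second. Let $Q_N$ be the spectral projection to $D\ge N$, and let $\Pi_j=Q_{2^j}-Q_{2^{j+1}}$. Since $\|Dv\|^2=\|v\|^2+\sum\|Z_jv\|^2$, we have $\|D\pi(g)D^{-1}\|\lesssim\|g\|^2$. Therefore
\begin{equation}\label{e:blocks}
\|\Pi_j\pi(g)\Pi_{j'}\|\lesssim\|g\|^2\,2^{-|j-j'|}.
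\end{equation}

\subsection{Hybrid forms}
For a unitary representation $\pi$ of $\Gamma_1$, let $L^2(\Gamma\bs\bbH,\pi)$ be the space of vector valued functions with $f(\gamma z)=\pi(\gamma_1)f(z)$ that are square integrable on $\calF$. Let $\Delta_\pi\ge0$ be the Laplacian on it. This space consists of the $K$-fixed vectors of an induced representation. So a point pair invariant with Selberg transform $h$ acts on it as $h(\sqrt{\Delta_\pi-1/4})$. Let $\lambda_0$ be the bottom of the spectrum of $\Delta_{\pi_0}$.

The representations $\pi_r$ and $L^2(G)$ are induced from the upper triangular group. They therefore act on Hilbert space valued functions on the circle, and the pointwise norm satisfies $|\pi(g)\vp|=\pi_0(g)|\vp|$. We view $\pi_k^\pm$ inside $L^2(G)$. In all these cases a hybrid form is a function $f(z,\xi)$, with $\xi$ on the circle.

\begin{lem}\label{l:bottom}
If $\pi$ is tempered or $\pi=L^2(G)$, then $\Delta_\pi\ge\lambda_0$. If $\delta>\frac12$ then $\lambda_0=\delta(1-\delta)$, and otherwise $\lambda_0\ge\frac14$.
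\end{lem}
\begin{proof}
The first claim is Herz's majorization: the heat kernel $p_t$ is positive, so $|e^{-t\Delta_\pi}f|\le e^{-t\Delta_{\pi_0}}|f|$.

For $s>\frac12$, the Green function $G_s=\int_0^\infty e^{s(1-s)t}p_t\,dt$ is positive, locally integrable, and comparable to $e^{-sd}$ at distance $d\ge1$. Let $e_R(z)=\sum_{d(z,\gamma i)\le R}\pi_0(\gamma_1)1$. By unfolding, the integral $\int_0^\infty e^{s(1-s)t}\ip{e^{-t\Delta}e_R}{e_R}dt$ is finite if and only if
\[
\sum_\gamma\ip{\pi_0(\gamma_1)1}{1}\,\|\gamma_2\|^{-2s}<\infty.
\]
This series also has abscissa $\delta$, because $1\lesssim\|g\|\ip{\pi_0(g)1}1\lesssim\log(2\|g\|)$ and $\|\gamma_1\|\lesssim\|\gamma_2\|^C$. If $s(1-s)<\lambda_0$, the integral is finite. Conversely, suppose it is finite. Every $f$ that is bounded and of bounded support on $\calF$ satisfies $|f|\lesssim e_R$ for some $R$. So its spectral measure lies in $[s(1-s),\infty)$. Such $f$ are dense, and hence $\lambda_0\ge s(1-s)$.
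\end{proof}

\section{Point pair invariants}
Let $A_L$ be the operator with kernel $1_{d(z,z')\le L}$. Call a pair $(z,z')$ \emph{$(\eps,L)$-wild} if $d(z,z')\le L$ and there are $\zeta,\zeta'\in[z,z']$ with
\[
d(\Phi\zeta,\Phi\zeta')\ge\eps L\qquad\text{or}\qquad|\hgt(\zeta)-\hgt(\zeta')|\ge\eps L.
\]
Let $W_{\eps,L}$ be the operator whose kernel is the indicator function of these pairs.

\begin{lem}\label{l:wild}
For each $\eps>0$ there is $c=c(\eps)>0$ such that, on the space $L^2(\Gamma\bs\bbH,L^2(G))=L^2(\Gamma\bs(G\times\bbH))$,
\[
\|A_L\|\lesssim e^{(\delta+\eps)L},\qquad\|W_{\eps,L}\|\lesssim e^{(\delta-c)L}.
\]
\end{lem}
\begin{proof}
We use Davies' method of exponential weights. Let $U(g,z)$ be one of the functions $\pm d(gi,\Phi z)$, $\pm\hgt(z)$. These are $\Gamma$-invariant and uniformly Lipschitz in $z$. Truncate $U$ for the moment so that it is bounded. Let $\tau>0$ be small and let $s=\delta+C'\tau^2$. Integration by parts gives
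\[
\Re\ip{(\Delta-s(1-s))f}{e^{2\tau U}f}\ge\big(\lambda_0-s(1-s)-C\tau^2\big)\|e^{\tau U}f\|^2.
\]
Since $\delta>\frac12$, the factor on the right is at least $\tau^2$ if $C'$ is large. So $\|e^{\tau U}(\Delta-s(1-s))^{-1}e^{-\tau U}\|\le\tau^{-2}$. The resolvent has kernel $G_s\gtrsim e^{-sd}$, and we remove the truncation by Fatou's lemma. This gives
\begin{equation}\label{e:davies}
\|e^{\tau U}A_Le^{-\tau U}\|\lesssim_\tau e^{(\delta+C'\tau^2)L}.
\end{equation}
The same argument with $U=0$ gives the first bound.

Let $(z,z')$ be wild and let $g\in G$. By Lemma \ref{l:path}(1), one of the four functions has oscillation at least $\eps L/3$ on $[z,z']$. So $U(g,z)-U(g,\zeta)\ge\eps L/6$ for one of them and some $\zeta\in[z,z']$. Integrating over $B(\zeta,1)$, we see that the kernel of $W_{\eps,L}$ is bounded by a constant times the kernel of
\[
e^{-\tau\eps L/6}\sum_U\sum_{0\le j\le L}\big(e^{\tau U}A_{j+2}e^{-\tau U}\big)A_{L-j+1}.
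\]
Now apply \eqref{e:davies} with $\tau$ small in terms of $\eps$.
\end{proof}

For a measure $\nu$ on $\Gamma_1$, let $\|\nu\|_G$ and $\|\nu\|_\Gamma$ be its convolution norms on $L^2(G)$ and $\ell^2(\Gamma_1)$. Recall that $\|\pi(\nu)\|\le\|\nu\|_G$ for tempered $\pi$. Let $\beta_L$ be the counting measure on $\{\gamma_1:d(i,\gamma i)\le L\}$, and let $\beta_{\eps,L}$ be its restriction to $\|g\|>e^{\eps L}$.

\begin{lem}\label{l:beta}
We have
\[
\|\beta_L\|_G\lesssim e^{(\delta+\eps)L},\qquad\|\beta_{\eps,L}\|_G\lesssim e^{(\delta-c(\eps))L},\qquad\|\beta_L\|_\Gamma\lesssim Le^{L/2}.
\]
\end{lem}
\begin{proof}
Let $\pi$ be $L^2(G)$ or $\ell^2(\Gamma_1)$. For $v\ge0$ put $e_v(z)=\sum_{d(z,\gamma i)\le1}\pi(\gamma_1)v$, so that $\|e_v\|\lesssim\|v\|$. Unfolding gives $\ip{\pi(\beta_L)v}{v'}\lesssim\ip{A_{L+2}e_v}{e_{v'}}$ for $v,v'\ge0$. The same holds with $\beta_{\eps,L}$ and $W_{\eps,L+2}$. This proves the first two bounds. For $\pi=\ell^2(\Gamma_1)$ the space of hybrid forms is $L^2(\bbH)$, on which $\|A_L\|\lesssim Le^{L/2}$.
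\end{proof}

\subsection{Closed geodesics}
The next lemma will allow us to truncate the trace.

\begin{lem}\label{l:classes}
The number of classes with $\gamma_2$ hyperbolic, $\ell_\gamma\le L$ and $|\tr\gamma_1|\le X$ is $O(e^{(\delta+\eps)L})$. For all but $O(e^{(\delta-c(\eps))L})$ of them, every $z$ on the axis of $\gamma_2$ satisfies
\begin{equation}\label{e:tame}
\hgt(z)<\eps L,\qquad d(\Phi z,\gamma_1\Phi z)<\eps L.
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{l:path}(2), there is a point $z_\gamma$ on the axis such that $d(\Phi z,\gamma_1\Phi z)\le R$ for all $z\in B(z_\gamma,1)$, where $R=C\log L$. For $z\in\bbH$, let $e_z$ be the sum of the $\Gamma$-translates of the indicator function of
\[
\{g:d(gi,\Phi z)\le R+1\}\times B(z,1).
\]
Then $\|e_z\|^2\lesssim L^Cm(z)$. Unfold $\ip{A_{L+4}e_z}{e_z}$ as a sum over $\Gamma$ of non-negative terms. If $z\in B(z_\gamma,1)$, the term of $\gamma$ is $\gtrsim1$. The image of $B(z_\gamma,1)$ modulo the centralizer of $\gamma$ has area $\gtrsim1$. Grouping the terms by conjugacy classes, we find that the number of classes is
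\[
\lesssim\int\ip{A_{L+4}e_z}{e_z}\,dz\lesssim L^C\|A_{L+4}\|.
\]
Here the integral is over the points of $\calF$ within distance $1$ of the convex core and with $\hgt(z)\le L+C$, and we used (G2).

Suppose that \eqref{e:tame} fails at $z'$. We may assume $z'\in[z_\gamma,\gamma z_\gamma]$. Then either $d(\Phi z_\gamma,\Phi z')\ge\frac12(\eps L-R)$ or $\hgt(z')\ge\eps L$. The segment also contains a point of bounded height. In both cases every pair in $B(z_\gamma,2)\times B(\gamma z_\gamma,2)$ is $(\frac\eps4,L+4)$-wild. So for these classes we may replace $A_{L+4}$ by $W_{\eps/4,L+4}$. Both claims now follow from Lemma \ref{l:wild}.
\end{proof}

\begin{rem}\label{r:small}
If $\delta\le\frac12$, then $\lambda_0\ge\frac14$, and the resolvent at $s=\frac12+\eps$ gives $\|A_L\|\lesssim e^{(1/2+\eps)L}$. The first half of the last proof then gives $\calN(T,I)\lesssim T^{1/2+\eps}$ for every $\eps>0$.
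\end{rem}

\section{The twisted spectrum}
\subsection{High frequencies}
Embed $G$ in the $3\times3$ matrices by $\Ad$. Let $H^{(t)}$ be the $t$-neighborhood of a set $H$ in the resulting metric, and let $\chi_a$ be the uniform probability density on the $a$-neighborhood of $1$. We use the following flattening lemma \cite[Lemma 4.1]{BIS}, which extends \cite[Lemma 2.5]{BdS} to non-compact simple groups.

\begin{lem}\label{l:flat}
For $\alpha,\kappa>0$ there is $\beta>0$ such that the following holds for all small $a>0$. Let $\mu$ be a symmetric probability measure on $G$ supported on $\|\Ad g\|\le a^{-\beta}$. Assume that $\mu*\mu(H^{(t)})\le a^{-\beta}t^\kappa$ for all $t\ge a$ and all proper closed connected subgroups $H$. If $\|\mu*\chi_a\|_2\ge a^{-\alpha}$, then $\|\mu*\mu*\chi_a\|_2\le a^\beta\|\mu*\chi_a\|_2$.
\end{lem}

We also need a mixing inequality that is uniform in the representation.

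\begin{lem}\label{l:mix}
Let $\pi$ be tempered, let $v=Q_Nv$ be a unit vector, and let $\Psi$ be a probability density supported on $\|g\|\le R$. Then
\[
\|\pi(\Psi)v\|\lesssim N^{-1/2}+RN^{-1/4}\|\Psi\|_2.
\]
\end{lem}
\begin{proof}
Let $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Choose three $K$-conjugates $n_j(x)$ of it with linearly independent generators. Fix a smooth probability density $\phi$ on $\R$ of small support. Put $M=N^{1/2}$ and $T_j=\int\phi(x)\pi(n_j(x/M))dx$. The product $T=T_1T_2T_3$ is given by a smooth bump function at scale $1/M$ on $G$, so $\|TZ_j\|\lesssim M$. Writing $v=(1-\sum Z_j^2)D^{-2}v$, we get $\|Tv\|\lesssim M/N$.

The vector $v-Tv$ is a sum of three vectors $v'=(1-T_j)v''$ with $\|v''\|\le1$. The ball $\|g\|\le R$ is bi-$K$-invariant, so we may assume $n_j=n$. In the Kirillov model, which is a subspace of $L^2(\R,d\xi)$, the element $n(x)$ acts by $e^{ix\xi}$ and the diagonal group acts by unitary dilations. Write $g=R_\alpha\operatorname{diag}(e^{u/2},e^{-u/2})n(x)$. Then $dg=\frac1\pi e^ud\alpha\,du\,dx$ and $e^u\le R^2$. For a unit vector $w$, apply Plancherel in $x$ and then integrate in $u$, as in the orthogonality relations for the affine group. This gives
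\[
\int_{\|g\|\le R}|\ip{\pi(g)v'}w|^2dg\lesssim R^2\int\frac{|v'(\xi)|^2}{|\xi|}d\xi\lesssim\frac{R^2}M,
\]
because $|v'(\xi)|\lesssim\min(1,|\xi|/M)|v''(\xi)|$. The lemma follows by Cauchy-Schwarz.
\end{proof}

\begin{prop}\label{p:high}
There are $c,C>0$ such that for $L\ge1$, every symmetric measure $0\le\nu\le\beta_L$ and every tempered $\pi$,
\[
\|\pi(\nu)Q_{e^{CL}}\|\lesssim e^{(\delta-c)L}.
\]
\end{prop}
\begin{proof}
We will choose $\eps$ depending only on $\Gamma$, and we may assume that $L$ is large in terms of $\eps$. By Lemma \ref{l:beta} we may also assume that $\nu$ is supported on $\|g\|\le e^{\eps L}$. Pairing the indicator functions of $\|g\|\le2$ and $\|g\|\le2e^{\eps L}$ shows that the total mass of $\nu$ satisfies
\begin{equation}\label{e:mass}
|\nu|\lesssim e^{\eps L}\|\nu\|_G\lesssim e^{(\delta+2\eps)L}.
\end{equation}
Put $c_0=\frac13(\delta-\frac12)$. If $|\nu|\le e^{(\delta-c_0)L}$ there is nothing to prove. Otherwise, by Lemma \ref{l:beta}, the probability measure $\mu=\nu/|\nu|$ satisfies $\|\mu\|_\Gamma\le e^{-c_0L}$.

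\emph{Step 1: escape from subgroups.} The function $J(x,y)=\tr(xyx^{-1}y^{-1})-2$ is a polynomial in the entries of $\Ad x$ and $\Ad y$. It vanishes exactly when $x$ and $y$ have a common complex eigenvector. In particular it vanishes on $H\times H$ for each proper closed connected subgroup $H$. By (G4) and Liouville's inequality there is $C_1\ge2$, depending only on $\Gamma$, such that for $x,y\in\supp\mu^{*2j}$ either $J(x,y)=0$ or $|J(x,y)|\ge e^{-C_1Lj}$. Put $\kappa=c_0/C_1$. We claim that
\begin{equation}\label{e:escape}
\mu^{*n}(H^{(t)})\le e^{C\eps Ln}t^\kappa\qquad\text{for }n\ge1/\eps,\quad t\ge e^{-C_1Ln}.
\end{equation}
We may assume $t\le1$. Let $S=H^{(t)}\cap\supp\mu^{*n}$. For $x,y\in S^{-1}S$ we have $|J(x,y)|\le te^{C_2\eps Ln}$ with $C_2$ absolute. Let $j<n$ be the largest integer with $te^{C_2\eps Ln}<e^{-C_1Lj}$. If $j\le0$, the right side of \eqref{e:escape} exceeds $1$ for a suitable $C$.

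If $j\ge1$, any two elements of $S^{-1}S\cap\supp\mu^{*2j}$ share an eigenvector. A non-trivial element has at most two eigenlines, so this set lies in the union of two solvable subgroups of $\Gamma_1$. For an amenable subgroup $\Lambda$, the representation $\ell^2(\Gamma_1/\Lambda)$ is weakly contained in $\ell^2(\Gamma_1)$, and so $\mu^{*2j}(\Lambda)\le\|\mu\|_\Gamma^{2j}$. Therefore
\[
\mu^{*n}(S)\le\sup_g\mu^{*j}(gS)\le\mu^{*2j}(S^{-1}S)^{1/2}\le2e^{-c_0Lj}\le2e^{c_0L}(te^{C_2\eps Ln})^\kappa.
\]
This proves \eqref{e:escape}.

\emph{Step 2: one dyadic block.} Take $\beta$ from Lemma \ref{l:flat} for this $\kappa$ and $\alpha=\frac1{40}$. Put $k_0=\lceil2/\beta\rceil$ and $c_1=2^{-k_0-5}C_1$. These numbers do not depend on $\eps$. Let $v=\Pi_jv$ be a unit vector with $N=2^j\ge e^{C_1L/\eps}$. Put $a=N^{-2}$ and $n=\lceil2\log N/(C_1L)\rceil$. Then
\[
1/\eps\le n\le\frac{4\log N}{C_1L},\qquad e^{-C_1Ln}\le a\le e^{-Ln}.
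\]
Consider the measures $\mu_k=\mu^{*2^kn}$ for $0\le k\le k_0$. If $\eps$ is small in terms of $\beta$ and $k_0$, they satisfy the first two assumptions of Lemma \ref{l:flat}, by \eqref{e:escape}. Also, $\mu_k*\chi_a$ is then supported on $\|g\|\le N^{1/20}$. Since $\|\mu_0*\chi_a\|_2\lesssim a^{-3/2}$, there is $k\le k_0$ with $\|\mu_k*\chi_a\|_2\le a^{-\alpha}=N^{1/20}$.

We have $\|\pi(\chi_a)v-v\|\lesssim a\|Dv\|\lesssim N^{-1}$. So Lemma \ref{l:mix} gives $\|\pi(\mu_k)v\|\lesssim N^{-3/20}$, which is at most $N^{-1/8}$ for large $L$. As $\pi(\mu)$ is self-adjoint,
\[
\|\pi(\mu)v\|\le\|\pi(\mu_k)v\|^{1/(2^kn)}\le e^{-c_1L}.
\]

\emph{Step 3: summing the blocks.} By Step 2 and \eqref{e:blocks}, for $2^j\ge e^{C_1L/\eps}$ and all $j'$,
\[
\|\Pi_{j'}\pi(\mu)\Pi_j\|\lesssim\min\big(e^{-c_1L},\,e^{2\eps L}2^{-|j-j'|}\big).
\]
Schur's test gives $\|\pi(\mu)Q_{2e^{C_1L/\eps}}\|\lesssim Le^{-c_1L}$. We conclude by \eqref{e:mass}, on taking also $\eps<c_1/4$.
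\end{proof}

\subsection{Discreteness}
\begin{prop}\label{p:window}
There are $\delta_1\in(\frac12,\delta)$ and $c>0$ with the following property. Let $\pi$ be tempered, and let $V_\pi$ be the spectral subspace on which $\Delta_\pi\le\delta_1(1-\delta_1)$. Then, uniformly in $\pi$ and in unit vectors $f\in V_\pi$,
\begin{equation}\label{e:tails}
\int_{z\in\calF,\ \hgt(z)\ge R}\|f(z)\|^2dz\lesssim e^{-cR},\qquad\int_\calF\|Q_Nf(z)\|^2dz\lesssim N^{-c}.
\end{equation}
The space $V_\pi$ is finite dimensional. It is zero for $\pi_r$ with $|r|$ large and for $\pi_k^\pm$ with $k$ large.
\end{prop}
\begin{proof}
Let $c_2<\delta-\frac12$ be admissible as the constant $c$ of Proposition \ref{p:high}, and put $\delta_1=\delta-c_2/2$. At the spectral value $s(1-s)$ with $s\in[\delta_1,1]$, the operator $A_R$ acts by $\int_{B(i,R)}\Im(z)^sdz\gtrsim e^{sR}$. So for each $R\ge1$ we can write $f=A_Rf'$ with $\|f'\|\lesssim e^{-\delta_1R}$.

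For a cyclic group $\Lambda$, the norm of $A_R$ on $L^2(\Lambda\bs\bbH)$ is $O(Re^{R/2})$, by amenability. By (G1), the norm of $f$ on $\hgt\ge R+C$ is thus $O(Re^{(1/2-\delta_1)R})$. This is the first estimate.

For $z\in\calF$, consider the map $\mathcal A_z:f'\mapsto(A_Rf')(z)$. We have $\mathcal A_z\mathcal A_z^*=\pi(\nu)$ for the symmetric measure
\[
\nu(\gamma_1)=\vol\big(B(z,R)\cap B(\gamma z,R)\big)\lesssim e^{R-d(z,\gamma z)/2}\,1_{d(z,\gamma z)\le2R}.
\]
Its part with $j-1\le d(z,\gamma z)<j$ is $O(e^{R-j/2}\beta_{j+2\hgt(z)})$. If $\hgt(z)\le R$ and $N=e^{CR}$ with $C$ large, Proposition \ref{p:high} gives $\|Q_N\mathcal A_z\|^2\lesssim e^{2\hgt(z)+2(\delta-c_2)R}$. Hence $\|Q_Nf(z)\|^2\lesssim e^{2\hgt(z)-c_2R}$. Integrate this over $\hgt(z)\le c_2R/4$, and use the first estimate on the rest of $\calF$. This gives the second estimate.

The unit ball of $V_\pi$ is bounded in the Sobolev space $H^1$, and $1-Q_N$ has finite rank. By \eqref{e:tails} and Rellich's lemma this ball is precompact, so $\dim V_\pi<\infty$. Finally, $Q_N=1$ when $N\le|r|$, respectively $N\le k$. So \eqref{e:tails} forces $V_\pi=0$ for large parameters.
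\end{proof}

\subsection{The lowest band}
\begin{prop}\label{p:band}
We have $\delta<1$, and there are $r_0>0$ and $\delta_2\in(\frac12,\delta)$ such that:
\begin{enumerate}
\item For $|r|\le r_0$, the bottom of the spectrum of $\Delta_{\pi_r}$ is a simple eigenvalue $s(r)(1-s(r))$ with $s(r)>\frac12$. It has a unit eigenfunction $\vp_r(z)=P(\Phi z,\cdot)^{ir}f_r(z)$. Both $s(r)$ and $f_r\in L^2(\Gamma\bs\bbH,\pi_0)$ are holomorphic near $[-r_0,r_0]$.
\item The function $s$ is even, $s(r)<\delta$ for real $r\ne0$, and $b=-\frac12s''(0)>0$.
\item Apart from these eigenvalues, the spectrum of $\Delta_\pi$ lies in $[\delta_2(1-\delta_2),\infty)$ for every tempered $\pi$.
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition \ref{p:window}, $\lambda_0$ is an isolated eigenvalue of $\Delta_{\pi_0}$. Let $f\ge0$ be non-zero. Then $e^{-\Delta}f(z,\xi)>0$ for all $\xi$ in a $\Gamma_1$-invariant set of positive measure. This set has full measure because $\Gamma_1$ is dense. By the Perron-Frobenius theorem, $\lambda_0$ is simple, with a unit eigenfunction $\vp_0>0$. If $\lambda_0$ were $0$, then $\vp_0$ would be an invariant vector of $\pi_0$. So $\delta<1$.

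For $\pi=\pi_r$ or $\pi=L^2(G)$, expanding the square gives
\begin{equation}\label{e:ground}
\|f\|^2-e^{\lambda_0}\ip{e^{-\Delta_\pi}f}f=\frac12\int\Big|\frac f{\vp_0}(z,\xi)-\frac f{\vp_0}(z',\xi)\Big|^2d\mathfrak m,
\end{equation}
where $d\mathfrak m=e^{\lambda_0}p_1(z,z')\vp_0(z,\xi)\vp_0(z',\xi)\,d\xi\,dz'dz$, with $z\in\calF$ and $z'\in\bbH$. Suppose that $f$ is a unit eigenfunction with eigenvalue $\lambda_0$. Then $f=\vp_0(z,\xi)e(\xi)$ for some function $e$. The function $|e|$ is $\Gamma_1$-invariant, so $|e|=1$. By the equivariance of $f$ and $\vp_0$, multiplication by $e$ intertwines $\pi_0$ with $\pi$ on $\Gamma_1$, and hence on $G$. This is impossible for $\pi=\pi_r$ with $r\ne0$. It is also impossible for $\pi=L^2(G)$, as $\pi_0$ is not square integrable. By Proposition \ref{p:window}, the bottom of the spectrum therefore exceeds $\lambda_0$ for each tempered $\pi\ne\pi_0$.

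Multiplication by $P(\Phi z,\cdot)^{ir}$ is an isometry from $L^2(\Gamma\bs\bbH,\pi_0)$ onto $L^2(\Gamma\bs\bbH,\pi_r)$. It turns the quadratic form of $\Delta_{\pi_r}$ into $\|\nabla f+irf\,\nabla\log P(\Phi z,\xi)\|^2$, and $\nabla\log P(\Phi z,\xi)$ is bounded. So the bottom of the spectrum is continuous in $r$. By complex conjugation it is even. The forms are a holomorphic family with a fixed domain, so perturbation theory \cite[Ch.~VII, \S4]{Ka} gives (1). Statement (3) follows by continuity, since by Proposition \ref{p:window} only bounded $r$ and $k$ need be considered.

It remains to show that $b\ne0$. Otherwise, the left side of \eqref{e:ground} at $f=\vp_r$ is $o(r^2)$. Let $\dot f$ be the derivative of $f_r$ at $0$. Along a sequence $r\to0$, the quotient $(\vp_r/\vp_0-1)/r$ converges almost everywhere to $i\log P(\Phi z,v)+\dot f/\vp_0$. By Fatou's lemma this limit does not depend on $z$. It is thus a $\Gamma_1$-invariant measurable function of $v\in\R^2$, and so it is constant. But $\dot f/\vp_0$ is homogeneous of degree $0$, so replacing $v$ by $tv$ changes the limit by $-2i\log t$. This is a contradiction.
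\end{proof}

\section{The hybrid trace formula}
Let $0<\omega<1$. Let $\psi$ be a smooth function supported on $[L-2,L]$, and let $F$ be an even smooth function supported on $[-X,X]$. Assume that their $j$-th derivatives are $O_j(\omega^{-j})$ for $j\ge0$. Define
\[
\hat h(v)=\frac{2\sinh(|v|/2)}{|v|}\psi(|v|),\qquad h(t)=\int_\R\hat h(v)e^{itv}dv,
\]
and put $\tilde h(r)=h(i(s(r)-\frac12))$.

\begin{thm}\label{t:trace}
There are $c,C>0$, depending only on $\Gamma$, such that
\begin{multline*}
\sum_{\{\gamma\}}\frac{\ell_{\gamma_0}\hat h(\ell_\gamma)}{2\sinh(\ell_\gamma/2)}F(\tr\gamma_1)\\
=\frac1\pi\int_{-r_0}^{r_0}\tilde h(r)\int_0^\infty F(x)E_r(x)\,dx\,dr+O(\omega^{-C}e^{(\delta-c)L}).
\end{multline*}
The sum is over the classes with $\gamma_2$ hyperbolic, and $\gamma_0$ is the primitive element of which $\gamma$ is a positive power.
\end{thm}

In the proof, we call a quantity \emph{negligible} if it is $O(\omega^{-C}e^{(\delta-c)L})$ for some such $c,C$.

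\subsection{Truncated kernels}
Let $k(z,z')$ be the point pair invariant with transform $h$. By the inversion formula for the Selberg transform, $k$ is supported on $d(z,z')\le L$ and $k=O(\omega^{-1})$. Let $C_0=8\operatorname{Lip}(\Phi)+8$. For a small $\eps$, to be fixed below, put
\[
Y=e^{C_0\eps L},\qquad\calF'=\{z\in\calF:\hgt(z)\le\eps L\}.
\]
Fix a smooth decreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Let $f(g)=F(\tr g)\chi(\|g\|^2/Y^2)$. We evaluate in two ways the truncated trace
\[
\mathcal T=\int_{\calF'}\sum_{\gamma\in\Gamma}k(z,\gamma z)f(\gamma_1)\,dz.
\]

\subsection{Geometric side}
By (G3), the non-hyperbolic $\gamma_2$ contribute $O(\omega^{-1}e^{(1/2+C\eps)L})$. This is negligible for small $\eps$. If we remove both truncations from the hyperbolic terms, the usual unfolding gives the left side of Theorem \ref{t:trace}.

The terms added in this way have $\hgt(z)>\eps L$ or $\|\gamma_1\|>Y$. They therefore satisfy the conjugation invariant condition
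\begin{equation}\label{e:bad}
\hgt(z)>\eps L\qquad\text{or}\qquad d(\Phi z,\gamma_1\Phi z)\ge C_0\eps L.
\end{equation}
We unfold them too. For a class of length $\ell$, the set $d(z,\gamma z)\le L$ lies within $\frac12(L-\ell)+O(1)$ of the axis. Its area modulo the centralizer is $O(Le^{(L-\ell)/2})$. Group the classes by the integer part of $\ell$. Since $\delta>\frac12$, the first part of Lemma \ref{l:classes} shows that the classes with $\ell\le(1-\eps)L$ are negligible. If $\ell>(1-\eps)L$ and $z$ satisfies \eqref{e:bad}, the nearest point of the axis violates \eqref{e:tame} with $\eps/3$ in place of $\eps$. These classes are negligible by the second part of that lemma. So $\mathcal T$ equals the left side of Theorem \ref{t:trace}, up to a negligible error.

\subsection{Spectral side}
By \eqref{e:planch},
\[
\mathcal T=\int_{\calF'}\int\tr\big(K_\pi(z)\pi(\check f)\big)\,d\pi\,dz,\qquad K_\pi(z)=\sum_\gamma k(z,\gamma z)\pi(\gamma_1).
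\]
The operator $K_\pi(z)$ is the value at $(z,z)$ of the kernel of $h(\sqrt{\Delta_\pi-1/4})$. For $\pi=\pi_r$ with $|r|\le r_0$, separate from it the rank one operator $\tilde h(r)\ip{\cdot}{\vp_r(z)}\vp_r(z)$.

On all of the remaining spectrum, Proposition \ref{p:band}(3) gives
\[
h(\sqrt{\lambda-1/4})\lesssim\omega^{-4}e^{\delta_2L}(1+\lambda)^{-2}.
\]
By the interior elliptic estimate on $B(z,1)$, the map $(1+\Delta_\pi)^{-1}$ followed by evaluation at $z$ has norm $O(m(z)^{1/2})$. So what remains of $K_\pi(z)$ has norm $O(\omega^{-4}e^{\delta_2L}m(z))$. Differentiating $f$ gives $\|\pi(\check f)D^4\|\lesssim(Y/\omega)^C$, and $\int\tr(D^{-4})d\pi<\infty$. The total remainder is thus $O(\omega^{-C}e^{(\delta_2+C\eps)L})$. We now fix $\eps$ so small that this and the non-hyperbolic contribution are negligible.

The function $f$ is invariant under conjugation by $K$. We may therefore compute $\ip{\pi_r(\check f)\vp_r(z)}{\vp_r(z)}$ in the coordinates \eqref{e:coord}, after rotating each point of the circle to $(1,0)$. The lowest band then contributes
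\begin{equation}\label{e:M}
\mathcal M=\frac1{4\pi^2}\int_{-r_0}^{r_0}\tilde h(r)\,r\tanh(\pi r)\int_0^\pi\!\!\int_\R c_r(\alpha)S(\alpha,u)e^{-iru}\,du\,d\alpha\,dr,
\end{equation}
where
\begin{align*}
c_r(\alpha)&=\int_{\calF'}\ip{\pi_r(R_{-\alpha})\vp_r(z)}{\vp_r(z)}\,dz,\\
S(\alpha,u)&=\int_\R F\big(2\cosh(\tfrac u2)\cos\alpha+y\sin\alpha\big)\,\chi\Big(\frac{2\cosh u+y^2}{Y^2}\Big)dy.
\end{align*}
Note that $S$ is supported on $|u|\lesssim L$, and that $S\lesssim\min(Y,1/\sin\alpha)$. So $\iint|S|\lesssim L^2$.

\subsection{Contribution of the lowest band}
We first show that the eigenfunctions drop out of \eqref{e:M}. This is the reason the limit law is universal. Put $U=\frac12\log Y$.

\begin{lem}\label{l:osc}
Let $a(r)$ be holomorphic in a fixed neighborhood of $[-r_0,r_0]$, with $a(r)\lesssim e^{U|\Im r|/2}$. Then $\int_{-r_0}^{r_0}\tilde h(r)a(r)e^{-iru}dr$ is negligible, uniformly for $|u|\ge U$.
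\end{lem}
\begin{proof}
We have $\tilde h(r)\lesssim e^{L\Re s(r)}$. As $s$ is real on the real axis, $\Re s(r)\le s(\Re r)+C|\Im r|^2$. Shift the contour to $\Im r=-\tau\operatorname{sgn}(u)$. The horizontal side contributes $O(e^{(\delta+C\tau^2)L-\tau U/2})$. The vertical sides contribute $O(e^{(s(r_0)+C\tau^2)L})$. Both are negligible for a small fixed $\tau$.
\end{proof}

By Proposition \ref{p:band}(1), $c_r(\alpha)$ extends holomorphically in $r$, on using $\vp_{\bar r}$ in the second slot. On the unit circle we have $|\log P(\Phi z,\cdot)|\le d(i,\Phi z)$. So the choice of $C_0$ gives $c_r(\alpha)\lesssim e^{U|\Im r|/2}$. By Lemma \ref{l:osc}, we may restrict \eqref{e:M} to $|u|\le U$.

In this range we can replace $c_r(\alpha)$ by $1$. There are two cases. If $\sin\alpha\ge Y^{-1/2}$, the support of $F$ forces $y=O(Y^{3/4})$. So $S(\alpha,u)=\int F/\sin\alpha$ does not depend on $u$. The $u$-integral is then a multiple of $\sin(rU)/r$. By Lemma \ref{l:osc} these $\alpha$ are negligible, both with $c_r(\alpha)$ and with $1$. If $\sin\alpha<Y^{-1/2}$, then \eqref{e:tails} with $N=Y^{1/4}$ and $R=\eps L$ gives $c_r(\alpha)=1+O(e^{-cL})$.

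It remains to integrate $S$ over $\alpha$. Put $w=2\cosh(\frac u2)$ and $q=x^2-w^2$. Suppose first that $\chi$ is the indicator function of $[0,\tau]$ with $1\le\tau\le2$, and put $y_0^2=\tau Y^2-2\cosh u$. Then
\[
\int_0^\pi S(\alpha,u)\,d\alpha=\int_\R F(x)\int_{|x-w\cos\alpha|\le y_0\sin\alpha}\frac{d\alpha}{\sin\alpha}\,dx.
\]
With $p=|x+w|\tan\frac\alpha2$, the inner integral becomes
\[
\int_{p>0,\ |p+q/p|\le2y_0}\frac{dp}p=\log\frac{(y_0+\sqrt{y_0^2-q})^2}{|q|}=\log\frac{4\tau Y^2}{|q|}+O(Y^{-1}).
\]
Our $\chi$ is an average of such indicator functions. Hence, for $|u|\le U$,
\[
\int_0^\pi S(\alpha,u)\,d\alpha=S_0-\int_\R F(x)\log|2\cosh u+2-x^2|\,dx+O(Y^{-1}),
\]
where $S_0=O(L)$ does not depend on $u$. By Lemma \ref{l:osc}, the contribution of $S_0$ is negligible.

\subsection{Collecting the terms}
Write $\log|2\cosh u+2-x^2|=|u|+g_x(u)$. The function $g_x$ is integrable, and it is $O(e^{-|u|})$ for large $u$. Explicitly,
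\begin{align*}
g_{2\cos(\theta/2)}(u)&=-2\sum_{n\ge1}\frac{\cos(n\theta)}ne^{-n|u|},\\
g_{2\cosh(\ell/2)}(u)&=\tfrac12\big(g_2(u+\ell)+g_2(u-\ell)\big)+\max(\ell-|u|,0).
\end{align*}
Using $\sum_{n\ge1}\frac{\cos(n\theta)}{n^2+r^2}=\frac{\pi\cosh((\pi-\theta)r)}{2r\sinh(\pi r)}-\frac1{2r^2}$, we find in both cases
\[
\int_\R g_x(u)e^{-iru}du=\frac2{r^2}-\frac{2\pi E_r(|x|)}{r\tanh(\pi r)}.
\]
Adding the integral of $|u|e^{-iru}$ over $[-U,U]$ gives
\begin{multline*}
\int_{-U}^U\log|2\cosh u+2-x^2|\,e^{-iru}du\\
=-\frac{2\pi E_r(|x|)}{r\tanh(\pi r)}+\frac{2U\sin(rU)}r+\frac{2\cos(rU)}{r^2}+O(e^{-U}).
\end{multline*}
After multiplication by $r\tanh(\pi r)$, the two oscillating terms are negligible by Lemma \ref{l:osc}. So, up to a negligible error,
\[
\mathcal M=\frac1{2\pi}\int_{-r_0}^{r_0}\tilde h(r)\int_\R F(x)E_r(|x|)\,dx\,dr.
\]
This proves Theorem \ref{t:trace}.\qed

\section{Counting and equidistribution}
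\begin{proof}[Proof of Theorem \ref{t:main}]
In Theorem \ref{t:trace} a primitive class has weight $\psi(\ell_\gamma)F(\tr\gamma_1)$. By (G3), the other classes contribute $O(e^{L/2})$. We also have
\[
\tilde h(r)=\int\psi(v)\frac{e^{s(r)v}}v\,dv+O(e^{L/2}).
\]
Divide $[\frac12\log T,\log T]$ into intervals of length at most $1$. Approximate the indicator function of each from above and below by functions $\psi$, and that of $\{|x|\in I\}$ by functions $F$, with transitions of width $\omega$. The upper and lower main terms differ by $O(\omega T^\delta)$ in total. The classes with $\rho_\gamma\le T^{1/2}$ number $O(T^{1/2})$. We obtain the first formula of the theorem with error
\[
O(\omega T^\delta+\omega^{-C}T^{\delta-c}+T^{1/2}),
\]
and we take $\omega$ to be a small negative power of $T$. The second formula follows by Laplace's method, from Proposition \ref{p:band}(2) and $E_r(x)=1+O(r^2)$.
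\end{proof}

\begin{proof}[Proof of Corollary \ref{c:angles}]
By Theorem \ref{t:main}, $|\tr\gamma_1|=2|\cos(\theta_\gamma/2)|$ is uniformly distributed in $[0,2]$. Inversion preserves $\rho_\gamma$ and changes the sign of $\theta_\gamma$, so the limit law of the angles is even. These two facts determine it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:energy}]
The function $f(z)=P(\Phi_0z,\cdot)^{1/2}$ is an equivariant field of unit vectors of $\pi_0$. For $w\in\bbH$, the gradient of $\log P(\cdot,\xi)$ at $w$ is a unit vector. Its direction is uniformly distributed with respect to $P(w,\xi)d\xi$. Hence $\|\nabla f(z)\|^2=\frac18|d\Phi_0(z)|^2$, and $\lambda_0\le\mathcal E/4<\frac14$. Lemma \ref{l:bottom} now gives $\delta>\frac12$ and $\delta(1-\delta)\le\mathcal E/4$. The last assertion follows from the Schwarz-Pick lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:veech}]
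After conjugation the groups have algebraic entries. Galois conjugation is injective and preserves parabolic elements, so $\Gamma$ is admissible. The modular embedding \cite{CW,Mo} provides a holomorphic or antiholomorphic equivariant map $\Phi_0$. If it were an isometry, $\sigma$ would fix $\tr(g)^2$ for all $g\in\Lambda$, and hence the invariant trace field. So Theorem \ref{t:energy} applies.

In genus two the trace field is real quadratic and the traces are algebraic integers. The dilatation is $\lambda=\rho_\gamma^{1/2}$, and $\lambda+\lambda^{-1}=|\tr\gamma_2|$. It is a Salem number exactly when the conjugate trace lies in $(-2,2)$. So the required count is $\calN(x^2,[0,2))$.
\end{proof}

We end with the Hecke groups. Let $\Lambda$ be generated by $-1/z$ and $z+2\cos\frac\pi q$, and consider the conjugate in which $\frac\pi q$ is replaced by $\frac{k\pi}q$, where $1<k<\frac q2$ and $(k,q)=1$. Here $\Phi_0$ is the conformal map between the triangles with angles $(\frac\pi2,\frac\pi q,0)$ and $(\frac\pi2,\frac{k\pi}q,0)$, continued by reflection. So $\mathcal E$ is the ratio $\frac{q-2k}{q-2}$ of their areas, and
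\[
\frac12+\sqrt{\frac{k-1}{2(q-2)}}\le\delta<1.
\]
The case $q=5$, $k=2$ is the example of the introduction.

\begin{thebibliography}{BCDT}
\bibitem[AD]{AD} A. Avila and V. Delecroix, \emph{Weak mixing directions in non-arithmetic Veech surfaces}, J. Amer. Math. Soc. 29 (2016).
\bibitem[BCDT]{BCDT} M. Belolipetsky, G. Cosac, C. D\'oria and G. Teixeira Paula, \emph{On multiplicities in length spectra of semi-arithmetic hyperbolic surfaces}, arXiv:2507.00211.
\bibitem[BdS]{BdS} Y. Benoist and N. de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. 205 (2016).
\bibitem[BS]{BS} E. Bogomolny and C. Schmit, \emph{Multiplicities of periodic orbit lengths for non-arithmetic models}, J. Phys. A 37 (2004); arXiv:nlin/0312057.
\bibitem[Bo]{Bo} J. Bourgain, \emph{Finitely supported measures on $SL_2(\R)$ which are absolutely continuous at infinity}, Lecture Notes in Math. 2050, Springer, 2012.
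\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $SU(2)$}, Invent. Math. 171 (2008).
\bibitem[BIS]{BIS} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. 208 (2017); arXiv:1503.06473.
\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[CF]{CF} M. Chow and E. Fromm, \emph{Joint equidistribution of maximal flat cylinders and holonomies for Anosov homogeneous spaces}, preprint, 2023.
\bibitem[CW]{CW} P. Cohen and J. Wolfart, \emph{Modular embeddings for some non-arithmetic Fuchsian groups}, Acta Arith. 56 (1990).
\bibitem[ELO]{ELO} S. Edwards, M. Lee and H. Oh, \emph{Cartan projections and the geometry of counting in higher rank}, arXiv:2611.20668.
\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1966.
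\bibitem[K1]{K1} D. Kelmer, \emph{Distribution of holonomy about closed geodesics in a product of hyperbolic planes}, Amer. J. Math. 134 (2012).
\bibitem[K2]{K2} D. Kelmer, \emph{Hybrid trace formula for a non-uniform irreducible lattice in $\PSL_2(\R)^n$}, arXiv preprint, 2012.
\bibitem[KOP]{KOP} D. M. Kim, H. Oh and W. Pan, \emph{Higher-rank local mixing for cusped positive representations}, arXiv:2610.12254.
\bibitem[Ko]{Ko} C. Kogler, \emph{Local limit theorem for random walks on symmetric spaces}, preprint, 2022.
\bibitem[La]{La} S. Lang, \emph{$SL_2(\R)$}, Springer, 1985.
\bibitem[MMO]{MMO} G. Margulis, A. Mohammadi and H. Oh, \emph{Closed geodesics and holonomies for Kleinian manifolds}, Geom. Funct. Anal. 24 (2014).
\bibitem[Mo]{Mo} M. M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. 19 (2006).
\bibitem[PS]{PS} R. Phillips and P. Sarnak, \emph{Geodesics in homology classes}, Duke Math. J. 55 (1987).
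\bibitem[Sa]{Sa} A. Sambarino, \emph{Quantitative properties of convex representations}, Comment. Math. Helv. 89 (2014).
\bibitem[SW]{SW} P. Sarnak and M. Wakayama, \emph{Equidistribution of holonomy about closed geodesics}, Duke Math. J. 100 (1999).
\end{thebibliography}
\end{document}
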